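\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dc}{\overline{\mathbb{D}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\vp}{\varphi}
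\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\MA}{MA}
\let\Re\relax\DeclareMathOperator{\Re}{Re}
\let\Im\relax\DeclareMathOperator{\Im}{Im}

\title{The range of the Calder\'on problem:\\ boundary conjugation, total positivity and resistor networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine which operators are Dirichlet-to-Neumann maps of conductivities on a ball, a conductivity being any finite measure with values in the positive semidefinite matrices. In dimension $2$ they are exactly the symmetric jump operators whose kernel is totally positive. This is the converse of a theorem of Ingerman and Morrow, and the continuum form of the Curtis--Ingerman--Morrow theorem on planar resistor networks. In dimension greater than $2$, every symmetric jump operator occurs. Using the boundary conjugation map of the underlying Dirac system, we then show that a uniformly elliptic measurable conductivity on the disc is determined, in harmonic coordinates, among all measures. It follows that resistor networks fitted to its boundary data converge to it, with no a priori bounds on the networks. Together these results characterize the Dirichlet-to-Neumann maps of uniformly elliptic measurable conductivities on the disc.
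\end{abstract}

\tableofcontents

\section{Introduction}\label{sec: intro}

A body with electrical conductivity $\gamma$ responds to a voltage $f$ on its boundary with the current $\Lambda_\gamma f=\nu\cdot\gamma\nabla u$, where $\dv(\gamma\nabla u)=0$ and $u=f$ on the boundary. Calder\'on \cite{Calderon} proposed to invert the map $\gamma\mapsto\Lambda_\gamma$. To do so one has to know whether this map is injective, and one has to know its range. In the plane the problem has a first-order form. The potential $u$ has a conjugate $v$, defined by $dv=*\gamma\,du$, and for smooth scalar $\gamma$ the function $\psi=\gamma^{1/2}u+i\gamma^{-1/2}v$ solves the Dirac equation $\bar\partial\psi=\frac12(\bar\partial\log\gamma)\overline\psi$. The boundary conjugation map $\Theta_\gamma$ sends the boundary value of $u$ to that of $v$, and its tangential derivative is $\Lambda_\gamma$. Valero \cite{Valero1,Valero2} introduced the analogous map for twisted Dirac operators on spin manifolds and proved that it determines real-analytic data.

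This paper is about the range. Given an operator on the boundary, is there a medium that produces it? We answer this question completely for conductivities that are allowed to degenerate, and in dimension $2$ we also answer it for uniformly elliptic measurable conductivities.

\vspace{5pt}

Much is known about injectivity. In the plane, Astala and P\"aiv\"arinta \cite{AP} proved it for bounded measurable scalar conductivities, following Nachman \cite{Nachman}. The anisotropic case, where uniqueness holds up to a change of variables, is treated in \cite{ALP1}, and degenerate conductivities in \cite{ALP2}. In higher dimensions, uniqueness for smooth scalar conductivities is due to Sylvester and Uhlmann \cite{SU}. Recent preprints establish it for smooth metrics and connections \cite{OAI1,OAI2}, and disprove it for bounded measurable conductivities in dimension $3$ \cite{OAI3}.

Much less is known about the range. The discrete problem was solved by Curtis, Ingerman and Morrow \cite{CIM} and by Colin de Verdi\`ere, Gitler and Vertigan \cite{CGV}: the response matrices of resistor networks in a disc are characterized by the signs of their circular minors. Ingerman and Morrow \cite{IM} showed in 1998 that the kernel of $\Lambda_\gamma$ obeys the same inequalities, which raises the question of whether these are the only constraints in the continuum. To our knowledge, converses have been available only in the presence of a rotation or translation symmetry \cite{Ingerman,KM}, where the problem reduces to Krein's theory of strings. Characterizations of a different kind are known when $\det\gamma=1$, where the conjugate pairs form an algebra \cite{HM,Sharafutdinov}. In dimension $3$, Camar-Eddine and Seppecher \cite{CS} showed that limits of conduction energies can contain arbitrary nonlocal interactions.

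The discrete theory also underlies a numerical method, in which one fits a network to finitely many measurements and reads the conductivity from the network \cite{BDG,BDGM}. A continuum limit was established for one-dimensional media in \cite{BDK}. We know of no convergence theorem for conductivities depending on two variables, and we shall prove one here.

\subsection{Main Results}\label{subsec: main}

Let $B\subset\R^n$, $n\ge2$, be the open unit ball and $S$ its boundary. When $n=2$ we write $\D$ for $B$. A \emph{generalized conductivity} is a finite Radon measure $\sigma$ on $B$ with values in the real symmetric positive semidefinite matrices. Its Dirichlet-to-Neumann form is
\begin{equation}\label{def Q}
Q_\sigma(f)=\inf\Big\{\int\sigma(\nabla u,\nabla u)\ :\ u\in C^\infty(\overline B),\ u|_S=f\Big\},\qquad f\in C^\infty(S,\R).
\end{equation}
We call a symmetric matrix function $\gamma$ \emph{elliptic} if it is measurable and $C^{-1}I\le\gamma\le CI$ for some $C$. In that case $Q_\gamma(f)=\langle\Lambda_\gamma f,f\rangle$. Passing from functions to measures is the same step that one takes in Krein's theory, where a string may have any mass distribution. A quadratic form and its polarization are denoted by the same letter.

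\begin{definition}\label{def: tp}
A quadratic form $Q$ on $C^\infty(S,\R)$ is a {\bf jump form} if
\begin{equation}\label{jump}
Q(f)=\frac12\iint\big(f(x)-f(y)\big)^2\,dJ(x,y)
\end{equation}
for a symmetric measure $J\ge0$ on $\{x\ne y\}\subset S\times S$ with $\iint|x-y|^2dJ<\infty$. When $n=2$, the form $Q$ is {\bf totally positive} if
\begin{equation}\label{tp}
\det\big(-Q(f_i,g_j)\big)_{i,j=1}^k\ge0
\end{equation}
for every $k\geq1$ and all smooth functions $f_1,\dots,f_k,g_k,\dots,g_1\ge0$ supported in disjoint closed arcs that lie around the circle in this order.
\end{definition}

If $J$ has a continuous density, then \eqref{tp} says that $\det(J(x_i,y_j))\ge0$ whenever $x_1,\dots,x_k,y_k,\dots,y_1$ are in cyclic order. Our first result identifies the range of $\sigma\mapsto Q_\sigma$ itself, and not only its closure.

\begin{bigtheorem}\label{thm A}
Let $Q$ be a quadratic form on $C^\infty(S,\R)$.
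\begin{enumerate}[{\em \ \ \ (1)}]
\item Suppose $n=2$. Then $Q=Q_\sigma$ for some generalized conductivity $\sigma$ if and only if $Q$ is a totally positive jump form. In that case one can take $\sigma=\cof D^2\vp$ for a convex function $\vp$ on $\D$.
\item Suppose $n\ge3$. Then $Q=Q_\sigma$ for some generalized conductivity $\sigma$ if and only if $Q$ is a jump form.
\end{enumerate}
\end{bigtheorem}

For the remaining statements let $n=2$. The generalized conductivities of the form $\cof D^2\vp$ are exactly those with $\dv\sigma=0$ in $\D$. We call $\vp$ the \emph{potential} of $\sigma$. It is unique up to an affine function. The condition $\dv\sigma=0$ says that the coordinates are harmonic, and it removes the freedom to change variables. If $\gamma$ is elliptic, let $X=(X_1,X_2)$ be the $\gamma$-harmonic map that equals the identity on $S$. It is a homeomorphism of $\Dc$ \cite{AN}, and in these coordinates $\gamma$ becomes the divergence-free measure
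\begin{equation}\label{stress gamma}
\sigma_\gamma=X_*\big(DX\,\gamma\,DX^{T}\,dx\big),
\end{equation}
which we call the \emph{stress} of $\gamma$. A resistor network in the disc also has a form and a stress (see Section \ref{subsec: networks}). Its stress is carried by finitely many segments, and its potential is piecewise affine. Convergence of forms will always mean convergence on each smooth function.

\begin{bigtheorem}\label{thm B}
Let $\gamma$ be an elliptic conductivity on $\D$.
\begin{enumerate}[{\em \ \ \ (1)}]
\item The stress $\sigma_\gamma$ is the only divergence-free generalized conductivity whose form is $Q_\gamma$.
\item Let $\cM_j$ be any sequence of networks, or of smooth elliptic conductivities on $\Dc$, whose forms converge to $Q_\gamma$. Then the stresses of $\cM_j$ converge weakly to $\sigma_\gamma$ as measures on $\Dc$. Their potentials converge locally uniformly, modulo affine functions, to that of $\sigma_\gamma$.
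\end{enumerate}
\end{bigtheorem}

Nothing is assumed in (2) about the graphs, the conductances, or the ellipticity constants of the $\cM_j$. Lemma \ref{lemma: sampling} produces suitable networks from the numbers $Q(\chi_i,\chi_j)$, where the $\chi_i$ are finitely many electrodes. Theorem \ref{thm B} is therefore a convergent reconstruction procedure, each step of which is a finite algebraic computation.

The same procedure can be run on any totally positive jump form, and it detects whether the form comes from an elliptic conductivity. Write $\MA(\vp)(E)=|\partial\vp(E)|$ for the Monge--Amp\`ere measure of a convex function. For a network $\cN$ with potential $\vp$, the measure $m_\cN=\MA(\vp)$ is a finite sum of point masses. The mass at a vertex $p$ is the area of the polygon $\partial\vp(p)$.

\begin{bigtheorem}\label{thm C}
Let $0<a\le b<\infty$. A quadratic form $Q$ on $C^\infty(S,\R)$ equals $Q_\gamma$ for an elliptic conductivity $\gamma$ on $\D$ with $a\le\det\gamma\le b$ if and only if
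\begin{enumerate}[{\em \ \ \ (1)}]
\item $Q$ is a totally positive jump form and $Q(f)\le C\|f\|_{H^{1/2}}^2$; and
\item for one, and then for every, sequence of networks $\cN_j$ whose forms converge to $Q$, the measures $m_{\cN_j}$ converge vaguely in $\D$ to a density $\varrho$ with $a\le\varrho\le b$.
\end{enumerate}
In that case $\varrho=(\det\gamma)\circ X^{-1}$.
\end{bigtheorem}

In isothermal coordinates, these are the forms of the scalar conductivities with values in $[\sqrt a,\sqrt b]$, up to a quasisymmetric change of the boundary parameter.

Several ideas in the proofs come from earlier work. Drawing a network in harmonic coordinates goes back to Tutte \cite{Tutte}, and lifting it to a convex surface goes back to Maxwell. Desbrun, Donaldson and Owhadi \cite{DDO} used divergence-free tensors and convex potentials to parametrize conductivities in impedance tomography. Lemma \ref{lemma: Lipschitz} is a variant of Rad\'o's gradient bound for saddle surfaces \cite[Ch.~12]{GT}. Proposition \ref{prop: points} is modelled on the Gleason--Kahane--\.Zelazko theorem \cite{Gleason,KZ}. Its proof uses the exponentially growing solutions of \cite{AP} and the degree argument that concludes that paper.

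\vspace{5pt}

Section \ref{sec: prelim} collects definitions and the results that we quote. In Section \ref{sec: range} we prove Theorem \ref{thm A}. The main step is Proposition \ref{prop: continuity}, which says that in the plane the form depends continuously on the stress, however degenerate the medium becomes. In Section \ref{sec: recovery} we recover the points of the disc from the boundary conjugation map and prove Theorems \ref{thm B} and \ref{thm C}.

\section{Preliminaries}\label{sec: prelim}

We discuss jump forms in Section \ref{subsec: jump}, networks and stresses in Section \ref{subsec: networks}, and the first-order system in Section \ref{subsec: conjugation}.

\subsection{Jump forms}\label{subsec: jump}

We shall use formula \eqref{def Q} also for measures on the closed ball. Since $Q_\sigma^{1/2}$ is a quotient of a Hilbertian seminorm, $Q_\sigma$ is a quadratic form. Clearly $Q_\sigma(f)\le C\|f\|_{C^1}^2$.

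Say that a form $Q$ has \emph{no local part} if $Q(f_m)\to0$ whenever $f_m$ is bounded in $C^1$ and tends to $0$ uniformly. Jump forms have this property by dominated convergence. So does $Q_\sigma$ if $\sigma$ does not charge $S$. Indeed, $f_m$ has an extension with bounded gradient supported in a collar whose width tends to $0$, and the $\sigma$-mass of these collars tends to $0$. We shall apply the property to the $2n$ functions
\begin{equation}\label{test}
m^{-1}\cos(mx_l),\qquad m^{-1}\sin(mx_l),\qquad l=1,\dots,n.
\end{equation}
The squares of their derivatives in any unit direction add up to $1$.

\begin{lemma}\label{lemma: limit}
If jump forms $Q_j$ converge to a form $Q$ with no local part, then $Q$ is a jump form.
\end{lemma}

\begin{proof}
The measure $|x-y|^2J_j$ has mass $2\sum_lQ_j(x_l)$, which is bounded in $j$. Regard it as a measure on the compact closure of the set of triples $(x,y,e)$ with $x\ne y$ and $e=(x-y)/|x-y|$, and let $\lambda$ be a weak limit point. The quotient $(f(x)-f(y))/|x-y|$ extends continuously to this set, with value $df_x(e)$ where $x=y$. Hence $Q$ is the sum of a jump form and $\frac12\int_{\{x=y\}}df(e)^2d\lambda$. Inserting the functions \eqref{test} gives $\lambda(\{x=y\})=0$.
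\end{proof}

If $\gamma$ is elliptic and smooth on $\overline B$, then $Q_\gamma$ is a jump form, by the following classical argument. The operator $\Lambda_\gamma$ is symmetric, pseudodifferential of order $1$, and annihilates constants. Its kernel off the diagonal is $-J$, where $0\le J\le C|x-y|^{-n}$; the sign comes from the maximum principle. We have $Q_\gamma(f)=-\frac12\int_S\Lambda_\gamma[(f-f(x))^2](x)\,dx$. This is \eqref{jump}, because $(f-f(x))^2$ vanishes to second order at $x$.

\begin{theorem}[Ingerman--Morrow \cite{IM}]\label{thm: IM}
If $\gamma$ is smooth and elliptic on a closed disc, then $Q_\gamma$ is totally positive.
\end{theorem}

The inequalities in \cite{IM} are stated pointwise and for scalar $\gamma$. Integration gives \eqref{tp}, and isothermal coordinates reduce the matrix case to the scalar one.

\subsection{Networks and stresses}\label{subsec: networks}

Let $n=2$. A \emph{network} is a finite graph embedded in $\Dc$, with a conductance $c_e>0$ on each edge, that meets $S$ only in a set of \emph{boundary vertices} $p_1,\dots,p_N$. We discard components that contain no boundary vertex. Its \emph{response matrix} is the matrix of the quadratic form on $\R^N$ obtained by minimizing $\sum_ec_e(u(e^+)-u(e^-))^2$ with the values $u(p_i)$ prescribed.

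\begin{theorem}[Curtis--Ingerman--Morrow \cite{CIM}; see also \cite{CGV}]\label{thm: CIM}
Let $A$ be a real symmetric $N\times N$ matrix with zero row sums. Suppose that $\det(-A_{i_rj_s})_{r,s=1}^k\ge0$ whenever $i_1,\dots,i_k,j_k,\dots,j_1$ are distinct and in cyclic order. Then $A$ is the response matrix of a network with $N$ boundary vertices in cyclic order.
\end{theorem}

By a \emph{medium} $\cM$ we mean either a network or a smooth elliptic conductivity $\gamma$ on $\Dc$. In the first case we identify each edge with $[0,1]$ and regard functions as defined on the edges as well as the vertices. The energy measure of two functions is
\[
\Gamma(u,w)=c_e\,u'w'\,ds\quad\text{on the edge }e,\qquad\text{respectively}\qquad\Gamma(u,w)=\gamma(\nabla u,\nabla w)\,dx.
\]
For $f\in C^\infty(S,\R)$ let $u^f$ be the harmonic extension of the boundary values of $f$. It satisfies $\int\Gamma(u^f,w)=0$ whenever $w$ vanishes on the boundary, and on a network it is affine along the edges. The form of the medium is $Q_\cM(f)=\int\Gamma(u^f,u^f)$. By the maximum principle, $u^f(z)=\int f\,d\omega_z$ for a probability measure $\omega_z$ on $S$.

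The map $X=(u^{x_1},u^{x_2})$ takes values in $\Dc$. The \emph{stress} of $\cM$ is the positive semidefinite measure on $\Dc$ with entries
\[
\sigma_{kl}=X_*\Gamma(X_k,X_l),
\]
in agreement with \eqref{stress gamma}. The chain rule gives $\int\Gamma(w\circ X,w\circ X)=\int\sigma(\nabla w,\nabla w)$ for smooth $w$. Therefore
\begin{equation}\label{stress basic}
Q_\cM\le Q_\sigma,\qquad\quad \tr\sigma(\Dc)=Q_\cM(x_1)+Q_\cM(x_2).
\end{equation}
Testing the equation for $X_k$ with $\eta_k\circ X$ gives
\begin{equation}\label{div free}
\int\sigma:\nabla\eta=0\qquad\text{for every smooth vector field $\eta$ on $\Dc$ that vanishes on }S,
\end{equation}
where $\sigma:\nabla\eta=\sum\sigma_{kl}\,\partial_l\eta_k$. So $\dv\sigma=0$ in $\D$. Two applications of the Poincar\'e lemma show that such a measure has the form
\[
\sigma=\cof D^2\vp=\begin{pmatrix}\partial_2^2\vp&-\partial_1\partial_2\vp\\-\partial_1\partial_2\vp&\partial_1^2\vp\end{pmatrix}\quad\text{in }\D,
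\]
and $\vp$ is convex because $\sigma\ge0$.

Suppose that divergence-free measures $\sigma_j$ converge weakly to $\sigma$ on $\Dc$. After subtracting affine functions, their potentials are bounded in $L^1$ by the Poincar\'e inequality. Being convex, they are then locally equi-Lipschitz. It follows that they converge locally uniformly, modulo affine functions, to the potential of $\sigma$. Their Monge--Amp\`ere measures therefore converge vaguely in $\D$ \cite[Ch.~1]{Gutierrez}.

\subsection{Boundary conjugation and exponentially growing solutions}\label{subsec: conjugation}

Let $\gamma$ be elliptic on $\D$, and extend it to $\C$ by the identity matrix. A \emph{conjugate pair} is a function $h=u+iv\in H^1_{\mathrm{loc}}$ such that $\nabla v$ is the rotation of $\gamma\nabla u$ by $+\pi/2$. Then $u$ is $\gamma$-harmonic, $v$ is harmonic for $\gamma/\det\gamma$, and $h$ is quasiregular. A nonconstant conjugate pair is thus open and discrete, with positive local degree at every point. In particular $\gamma$-harmonic functions have the unique continuation property. We refer to \cite{AIM} for these facts.

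For $f\in C^\infty(S,\R)$ let $v^f$ be the conjugate of $u^f$ in $\D$ with mean zero on $S$. The \emph{boundary conjugation map} is $\Theta_\gamma f=v^f|_S$, and it satisfies
\begin{equation}\label{Theta}
\partial_\theta\,\Theta_\gamma f=\Lambda_\gamma f.
\end{equation}
For every $\alpha>0$ there is $\beta>0$ such that
\begin{equation}\label{Holder}
\|u^f+iv^f\|_{C^\beta(\Dc)}\le C\|f\|_{C^\alpha(S)}.
\end{equation}
For $u^f$ this is the boundary H\"older estimate \cite[Ch.~8]{GT}. Caccioppoli's inequality and the interior estimate then bound the oscillation of $v^f$ by $Cd^\beta\|f\|_{C^\alpha}$ on each disc of radius $d$ at distance $4d$ from $S$. Summing along chains of such discs gives the estimate for $v^f$.

For a scalar conductivity $s$, the conjugate pairs are the solutions of $\bar\partial h=\mu\overline{\partial h}$ with $\mu=(1-s)/(1+s)$. We shall use the following results of \cite[\S\S4--8]{AP}; see also \cite[Ch.~18]{AIM}.

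\begin{theorem}[Astala--P\"aiv\"arinta]\label{thm: AP}
Let $\mu$ be real, measurable and supported in $\Dc$, with $\|\mu\|_\infty<1$. There are continuous functions $f^\pm(z,k)=e^{ikz}M^\pm(z,k)$ on $\C\times\C$ that solve $\bar\partial_zf^\pm=\pm\mu\overline{\partial_zf^\pm}$, with $f^\pm(z,0)=1$ and $M^\pm=1+O(1/z)$ as $z\to\infty$. Put $u^\pm=\Re f^\pm+i\Im f^\mp$. Then:
\begin{enumerate}[{\em \ \ \ (i)}]
\item The functions $M^\pm$ have no zeros, and $\Re(M^+/M^-)>0$. For $z$ in a compact set, $|f^\pm(z,k)|\le e^{C|k|}$.
\item We have $\partial_{\bar k}u^\pm=\tau^\pm(k)\overline{u^\pm}$, where $\tau^\pm$ is independent of $z$ and $|\tau^\pm|\le1$.
\item We have $u^\pm=\exp\delta^\pm$, where $\delta^\pm$ is continuous, $\delta^\pm(z,0)=0$, and $\delta^\pm(z,k)=ikz+o(|k|)$ as $k\to\infty$ for each fixed $z$.
\end{enumerate}
\end{theorem}

Both $f^+$ and $if^-$ are conjugate pairs for $s$. Hence so is
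\begin{equation}\label{psi}
\psi_{k,c}=(\Re c)f^++i(\Im c)f^-=\Re(cu^+)+i\Im(cu^-),\qquad c\in\C.
\end{equation}
By (i), $\psi_{k,c}$ has no zeros when $c\ne0$. Outside $\Dc$ it is holomorphic and equals $e^{ikz}(c+O(1/z))$. Note also that $e^{-ikz}u^\pm\to1$ as $z\to\infty$, so that $\delta^\pm(z,k)-ikz$ is bounded in $z$ for fixed $k$.

\section{The range of $\sigma\mapsto Q_\sigma$}\label{sec: range}

In Section \ref{subsec: necessity} we show that the conditions of Theorem \ref{thm A} are necessary. Section \ref{subsec: continuity} contains the continuity result for planar media. We prove sufficiency for $n=2$ in Section \ref{subsec: n=2} and for $n\ge3$ in Section \ref{subsec: n>2}.

\subsection{Necessity of the conditions}\label{subsec: necessity}

Let $\sigma$ be a generalized conductivity. We shall show that $Q_\sigma$ is a limit of forms of smooth elliptic conductivities on balls. Since $Q_\sigma$ has no local part, it is then a jump form by Lemma \ref{lemma: limit}. If $n=2$ it is totally positive by Theorem \ref{thm: IM}.

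Given $f$, let $F(x)=\kappa(|x|)f(x/|x|)$, where $\kappa$ is a fixed smooth function that vanishes near $0$ and equals $1$ on $[1/2,\infty)$. Let $\rho_\delta\geq0$ be an even mollifier supported in $\{|x|<\delta\}$, put $\gamma_\delta=\sigma*\rho_\delta+\delta I$, and define
\[
Q^\delta(f)=\min\Big\{\int_{|x|<1+2\delta}\gamma_\delta(\nabla u,\nabla u)\,dx\ :\ u\in H^1,\ u=F\text{ for }|x|>1-2\delta\Big\}.
\]

We claim that $Q^\delta\to Q_\sigma$ as $\delta\to0$. If $u$ is a competitor in \eqref{def Q}, then $u-F$ vanishes on $S$, so it can be cut off in an arbitrarily thin collar while its gradient stays bounded. The mass of $\sigma$ in the collar tends to $0$. Hence it suffices in \eqref{def Q} to use functions equal to $F$ near $S$. Extended by $F$, these are admissible for $Q^\delta$ when $\delta$ is small, and so $\limsup Q^\delta(f)\le Q_\sigma(f)$. Conversely, if $u$ is admissible for $Q^\delta$, then Jensen's inequality gives
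\[
\int\gamma_\delta(\nabla u,\nabla u)\,dx\ge\int\sigma\big(\nabla(u*\rho_\delta),\nabla(u*\rho_\delta)\big)\ge Q_\sigma\big((F*\rho_\delta)|_S\big).
\]
The right-hand side tends to $Q_\sigma(f)$, and the claim follows.

Now let $\vartheta$ be smooth, zero on $[0,1-2\delta]$ and positive beyond. Consider the smooth elliptic conductivities $\gamma_\delta+M\vartheta(|x|)\,x\otimes x$ on the ball of radius $1+2\delta$, whose boundary we identify radially with $S$. Their forms are at most $Q^\delta$. As $M\to\infty$ their minimizers are bounded in $H^1$. Any weak limit has zero radial derivative for $|x|>1-2\delta$, and so equals $F$ there. Hence these forms converge to $Q^\delta$. All the forms above are bounded by $C\|f\|_{C^1}^2$ with the same $C$, as one sees by using $F$ as a competitor. A diagonal argument over a countable dense set of functions $f$ gives the required sequence.

\subsection{Continuity of the form with respect to the stress}\label{subsec: continuity}

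Let $n=2$. Planarity enters through the next lemma, whose constant does not depend on the medium.

\begin{lemma}\label{lemma: Lipschitz}
There is an absolute constant $C$ such that, for every medium and all points $z,z'$ of it,
\begin{equation}\label{Lipschitz}
|u^f(z)-u^f(z')|\le C\|f\|_{C^2}\,|X(z)-X(z')|.
\end{equation}
\end{lemma}

\begin{proof}
Put $\nu=\omega_z-\omega_{z'}$. We first show that $\nu$ changes sign at most twice around the circle. In a network we may assume that $z$ and $z'$ are vertices, by subdividing edges into conductors in series. If one of the two points is on the boundary, the assertion is clear. Otherwise let $G=G_z-G_{z'}$ be the difference of the Dirichlet Green functions, so that $\nu$ is the boundary flux of $G$. On a network this means that $\nu(\{p\})=\sum c_eG(q)$, summed over the edges $e=pq$ at $p$.

By the maximum principle, every component of $\{G>0\}$ contains $z$, and every component of $\{G<0\}$ contains $z'$. Both sets are therefore connected. Two boundary points at which the flux is positive can thus be joined through $\{G>0\}$, and two at which it is negative can be joined through $\{G<0\}$. Such paths are disjoint and lie in the disc, so their endpoints cannot alternate around $S$. This proves the assertion.

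After a rotation there is consequently $\alpha\in(0,\pi/2]$ such that the measure $\ell\nu$ has one sign, where
\[
\ell(\theta)=\cos\theta-\cos\alpha=-2\sin\tfrac{\theta-\alpha}2\,\sin\tfrac{\theta+\alpha}2 .
\]
Choose $c_0,c_1$ so that $g=f-c_0-c_1\sin\theta$ vanishes at $\pm\alpha$. Then $|c_1|\le\frac\pi2\|f'\|_\infty$. For $|\theta|\le\pi$ we have $|\theta\pm\alpha|\le3\pi/2$, and so
\[
|g(\theta)|\le\tfrac12\|g''\|_\infty|\theta-\alpha|\,|\theta+\alpha|\le C\|f\|_{C^2}|\ell(\theta)|.
\]
Since $\ell\nu$ has one sign and $\nu$ has total mass zero,
\[
\Big|\int f\,d\nu\Big|\le|c_1|\,\Big|\int\sin\theta\,d\nu\Big|+C\|f\|_{C^2}\Big|\int\cos\theta\,d\nu\Big|.
\]
This gives \eqref{Lipschitz}, because $\int f\,d\nu=u^f(z)-u^f(z')$ and $\int x\,d\nu=X(z)-X(z')$.
\end{proof}

\begin{proposition}\label{prop: continuity}
Let $\cM_j$ be media whose stresses $\sigma_j$ converge weakly on $\Dc$ to a measure $\sigma$. Then $Q_{\cM_j}\to Q_\sigma$. If $Q_\sigma$ has no local part, then $\sigma(S)=0$, so that $\sigma$ is a divergence-free generalized conductivity.
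\end{proposition}

\begin{proof}
Fix $f$. By \eqref{stress basic}, $Q_{\cM_j}(f)\le\int\sigma_j(\nabla u,\nabla u)$ for every smooth extension $u$ of $f$. Hence $\limsup Q_{\cM_j}(f)\le Q_\sigma(f)$. Pass to a subsequence along which $Q_{\cM_j}(f)$ converges to its lower limit $q$. We must show that $Q_\sigma(f)\le q$.

Adding isolated boundary vertices to a network changes neither its form nor its stress. We may therefore assume that the boundary vertices become dense in $S$. Let $u_j$ be the harmonic extension of $f$ in $\cM_j$, let $X^j$ be the harmonic map, and fix a smooth extension $F$ of $f$ to $\Dc$. By Lemma \ref{lemma: Lipschitz} and the extension theorem for Lipschitz functions,
\[
u_j=(F+W_j)\circ X^j,
\]
where the $W_j$ are uniformly Lipschitz on $\Dc$ and vanish on the boundary of $\cM_j$. Along a further subsequence, $W_j$ converges uniformly to a Lipschitz function $W$ with $W|_S=0$.

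Let $\eta$ be any smooth vector field on $\Dc$. Test the equation for $X^j_k$ with $(\eta_k\circ X^j)(u_j-F\circ X^j)$, which vanishes on the boundary, and sum over $k$. This gives
\[
\sum_k\int(\eta_k\circ X^j)\,\Gamma(X^j_k,u_j)=\int\sigma_j(\eta,\nabla F)-\int W_j\,\sigma_j:\nabla\eta.
\]
By the Cauchy--Schwarz inequality, the square of the left-hand side is at most $Q_{\cM_j}(f)\int\sigma_j(\eta,\eta)$. No derivative falls on $W_j$ on the right-hand side, so we can pass to the limit:
\begin{equation}\label{key}
\Big(\int\sigma(\eta,\nabla F)-\int W\,\sigma:\nabla\eta\Big)^2\le q\int\sigma(\eta,\eta).
\end{equation}

By truncating and mollifying $W$ we obtain $w_m\in C_c^\infty(\D)$ with uniformly bounded gradients and $w_m\to W$ uniformly. Let $L^2(\sigma)$ be the Hilbert space completion of the smooth vector fields in the seminorm $(\int\sigma(\eta,\eta))^{1/2}$. A subsequence of $\nabla(F+w_m)$ converges weakly in $L^2(\sigma)$ to some $\xi$. The measure $\sigma$ inherits \eqref{div free}, and applying this to $w_m\eta$ gives $\int\sigma(\eta,\nabla w_m)=-\int w_m\,\sigma:\nabla\eta$. The left-hand side of \eqref{key} is therefore $\langle\eta,\xi\rangle^2_{L^2(\sigma)}$, and so $\|\xi\|^2\le q$. By Mazur's lemma, convex combinations of the $\nabla(F+w_m)$ converge strongly to $\xi$. These are gradients of smooth functions with boundary value $f$. Hence $Q_\sigma(f)\le q$.

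For the last statement, apply \eqref{div free} to $\eta=\vartheta(|x|)x$, where $\vartheta(1)=0$, $\vartheta'(1)=1$, $|\vartheta'|\le2$, and the support of $\vartheta$ shrinks to $\{1\}$. In the limit we get $\int_S\sigma(x,x)=0$. Since $\sigma\ge0$, its restriction to $S$ is $\lambda\,e\otimes e$, with $e$ the unit tangent and $\lambda$ a nonnegative measure. Thus $Q_\sigma(f)\ge\int_S(f')^2d\lambda$. If $Q_\sigma$ has no local part, the functions \eqref{test} give $\lambda=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm A} for $n=2$}\label{subsec: n=2}

Let $Q$ be a totally positive jump form. Divide $S$ into $N$ arcs of length $d=2\pi/N$, with midpoints $p_i$, and let $0<\eps<1/4$. Choose smooth functions $0\le\chi_i\le1$ such that $\chi_i$ is supported in the arc of length $(1-\eps)d$ centred at $p_i$, and equals $1$ on the concentric arc of length $(1-2\eps)d$. Put
\begin{equation}\label{sampling}
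A_{ij}=Q(\chi_i,\chi_j)\quad(i\ne j),\qquad A_{ii}=-\sum_{j\ne i}A_{ij}.
\end{equation}
The minors in Theorem \ref{thm: CIM} involve no diagonal entries, so they are nonnegative by \eqref{tp}. Hence $A$ is the response matrix of a network $\cN_N$ with boundary vertices $p_i$.

\begin{lemma}\label{lemma: sampling}
The numbers $\eps=\eps_N$ and the positions of the arcs can be chosen so that $Q_{\cN_N}\to Q$.
\end{lemma}

\begin{proof}
Let $\lambda=|x-y|^2J$, a finite measure that does not charge the diagonal. Let $\eps_N\to0$ so slowly that $\eps_N^{-2}\lambda(\{|x-y|\le d\})\to0$. By averaging over rotations, we can place the arcs so that the pairs $(x,y)$ with $x$ or $y$ outside $\{\sum\chi_i=1\}$ have $\lambda$-measure $O(\eps_N)$. Since $-A_{ij}=\iint\chi_i(x)\chi_j(y)\,dJ$ for $i\ne j$, we have
\[
Q_{\cN_N}(f)=\frac12\iint\sum_{i\ne j}\chi_i(x)\chi_j(y)\,\frac{(f(p_i)-f(p_j))^2}{|x-y|^2}\,d\lambda(x,y).
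\]
On the support of the $(i,j)$ term, $|p_i-p_j|\le|x-y|+d$ and $|x-y|\ge c\,\eps_Nd$. Where $|x-y|\le d$, the integrand is therefore $O(\eps_N^{-2})$, and the contribution of this region tends to $0$. Elsewhere the integrand is uniformly bounded, and it converges in $\lambda$-measure to $(f(x)-f(y))^2/|x-y|^2$.
\end{proof}

By \eqref{stress basic} the stresses of the networks $\cN_N$ have bounded mass, so a subsequence converges weakly on $\Dc$ to a measure $\sigma$. Proposition \ref{prop: continuity} gives $Q_\sigma=Q$. A jump form has no local part, so the same proposition shows that $\sigma$ is a divergence-free generalized conductivity. Thus $\sigma=\cof D^2\vp$ with $\vp$ convex, and Theorem \ref{thm A} is proved for $n=2$.\qed

\subsection{Proof of Theorem \ref{thm A} for $n\ge3$}\label{subsec: n>2}

Let $Q$ be given by \eqref{jump}. We shall join each pair $(x,y)$ by a wire, and show that for a generic choice of wires they exchange no current.

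Let $\cX$ be the set of measurable families $c=(c_{xy})$ of $H^1$ curves $c_{xy}:[0,1]\to\overline B$ from $x$ to $y$ such that $c'\in L^2(J\otimes ds)$. With the distance $\|c'-\tilde c'\|_{L^2(J\otimes ds)}$ it is a complete metric space. It is nonempty because it contains the family of chords. Each $c\in\cX$ defines a finite positive semidefinite measure $\sigma_c$ on $\overline B$ by
\[
\int\sigma_c(\eta,\eta)=\frac12\iint\int_0^1\big(\eta(c_{xy})\cdot c_{xy}'\big)^2\,ds\,dJ .
\]
The map $c\mapsto\sigma_c$ is weakly continuous, since along a subsequence of any convergent sequence almost every curve converges uniformly. The Cauchy--Schwarz inequality on each curve gives $Q_{\sigma_c}\ge Q$. For $f\in C^\infty(S,\R)$ and $\eps>0$, the set
\[
\mathcal O_{f,\eps}=\{c\in\cX:\ Q_{\sigma_c}(f)<Q(f)+\eps,\ \ \tr\sigma_c(S)<\eps\}
\]
is open, because both quantities are upper semicontinuous in $c$.

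We claim that $\mathcal O_{f,\eps}$ is dense. Given $c\in\cX$, we construct a family $\tilde c$ depending on small parameters $d$, $t$ and $e$, chosen in this order. For $|x-y|<d$, let $\tilde c_{xy}$ be the shortest geodesic of $S$ from $x$ to $y$, run at constant speed. The total energy of these curves, and of those that they replace, tends to $0$ with $d$.

The set $P=\{|x-y|\ge d\}$ has finite $J$-measure. On $P$, approximate $c$ within $e$ in $L^2(J;H^1)$ by a family $\hat c$ that takes finitely many values $c^1,\dots,c^M$, each a curve with endpoints on $S$. By smoothing and pushing inward, we can take the $c^l$ to be smooth and to meet $S$ only at their endpoints. Since $n\ge3$, a further small perturbation makes them embedded and pairwise disjoint. For $(x,y)\in P$, let $\tilde c_{xy}$ follow a shortest geodesic of $S$ from $x$ to $\hat c_{xy}(0)$ in time $t$, then $\hat c_{xy}$ in time $1-2t$, and then a shortest geodesic of $S$ to $y$ in time $t$. The first and last pieces have total energy $O(e^2/t)$. It follows that $\tilde c$ is arbitrarily close to $c$, and that $\tr\sigma_{\tilde c}(S)$ is arbitrarily small.

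Let $F$ be a smooth extension of $f$. For each $l$ choose $w_l\in C_c^\infty(0,1)$ so that $F\circ c^l+w_l$ is as close as we like in $H^1$ to the affine function with the same endpoint values. The arcs are embedded and disjoint, so there is $w\in C_c^\infty(B)$ with $w\circ c^l=w_l$ for every $l$. As $w$ vanishes near $S$, the competitor $F+w$ gives
\[
Q_{\sigma_{\tilde c}}(f)\le\frac1{2(1-2t)}\iint_P\big(f(\hat c_{xy}(0))-f(\hat c_{xy}(1))\big)^2\,dJ+\|\nabla F\|_\infty^2\tr\sigma_{\tilde c}(S).
\]
This is less than $Q(f)+\eps$ for a suitable choice of the parameters, which proves the claim.

By Baire's theorem, some $c$ belongs to $\mathcal O_{f,1/m}$ for all $m$ and for all $f$ in a countable $C^1$-dense set. Then $\sigma_c(S)=0$, and $Q_{\sigma_c}=Q$ on that set. Both forms are continuous in the $C^1$ norm, so they are equal. This completes the proof of Theorem \ref{thm A}.\qed

\section{Recovering elliptic conductivities from $\Theta_\gamma$}\label{sec: recovery}

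From now on $n=2$. The proof of uniqueness in \cite{AP} compares the asymptotics of the exponentially growing solutions of two conductivities. No such asymptotics are available when one of them is a measure. All that survives for the degenerate medium is the argument principle, and in Section \ref{subsec: points} we show that this is enough to identify points. Theorems \ref{thm B} and \ref{thm C} are then proved in Sections \ref{subsec: proof B} and \ref{subsec: proof C}.

\subsection{Points as functionals on conjugate pairs}\label{subsec: points}

For an elliptic conductivity $\gamma$ on $\D$, consider the real vector space
\[
\cW=\{u^f+iv^f+it:\ f\in C^\infty(S,\R),\ t\in\R\}\subset C(\Dc).
\]

\begin{proposition}\label{prop: points}
Let $\chi:\cW\to\C$ be real-linear, with $\chi(h)\in h(\Dc)$ for every $h\in\cW$. Then there is $w\in\Dc$ such that $\chi(h)=h(w)$ for every $h\in\cW$.
\end{proposition}

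\begin{proof}
Since $|\chi(h)|\le\|h\|_\infty$, the functional extends to the uniform closure of $\cW$ and satisfies the same hypothesis there. This closure contains every conjugate pair defined near $\Dc$. Indeed, such a pair is H\"older continuous, so we can mollify the boundary values of its real part and apply \eqref{Holder}. If $h=u+iv$, then $\min u\le\Re\chi(h)\le\max u$, and similarly for $v$. By the Hahn--Banach and Riesz theorems there are probability measures $\omega^\pm$ on $\Dc$ such that
\[
\chi(u+iv)=\int u\,d\omega^++i\int v\,d\omega^- .
\]

A quasiconformal homeomorphism of $\C$ transforms $\gamma$ into a scalar elliptic conductivity $s$ that equals $1$ outside the image $\Omega$ of $\D$ \cite{ALP1}. After a dilation we may assume that $\overline\Omega\subset\D$. We transport $\chi$ and $\omega^\pm$ to $\overline\Omega$, apply Theorem \ref{thm: AP} to $s$, and put
\[
U^\pm(k)=\int u^\pm(z,k)\,d\omega^\pm(z).
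\]
The function $\psi_{k,c}$ in \eqref{psi} has no zeros for $c\ne0$. By hypothesis, therefore, the real-linear map $c\mapsto\chi(\psi_{k,c})=\Re(cU^+)+i\Im(cU^-)$ is injective. Its determinant is $\Re(U^+\overline{U^-})$, which equals $1$ at $k=0$. Hence
\begin{equation}\label{positive det}
\Re\big(U^+(k)\overline{U^-(k)}\big)>0\qquad\text{for all }k\in\C.
\end{equation}

\medskip\noindent{\bf The growth of $U^\pm$}\medskip

\noindent Fix one sign and drop it from the notation. By \eqref{positive det} we can write $U=e^L$, with $L$ continuous and $L(0)=0$. The measure $\omega$ is real, so Theorem \ref{thm: AP} gives $\partial_{\bar k}U=\tau\overline U$ and $|U|\le2e^{C|k|}$. Thus $L$ and all the functions $\delta(z,\cdot)$ solve
\begin{equation}\label{log eq}
\partial_{\bar k}L=\tau\,e^{-2i\Im L}.
\end{equation}
This equation is invariant under the addition of a constant in $\R+2\pi i\Z$. The difference $g$ of two solutions satisfies $|\partial_{\bar k}g|\le2|g|$. By the similarity principle, $g$ is locally the product of a holomorphic function and a continuous function without zeros. So unless $g\equiv0$, its zeros are isolated and have positive index.

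For $R\ge1$ put $L_R(k)=L(Rk)/R$. Then $|\partial_{\bar k}L_R|\le1$, $L_R(0)=0$ and $\Re L_R\le C(1+|k|)$. On the disc of radius $2r$, $r\geq 1$, subtract from $L_R$ the Cauchy transform of $\partial_{\bar k}L_R$, which is $O(r)$. The remainder is holomorphic, its real part is at most $Cr$, and its value at $0$ is $O(r)$. The Borel--Carath\'eodory inequality gives $|L_R|\le Cr$ for $|k|\le r$. It follows that $L_R$ is bounded in $W^{1,4}_{\mathrm{loc}}$. Along some sequence $R_m\to\infty$ it therefore converges locally uniformly to a function $L_\infty\in W^{1,4}_{\mathrm{loc}}$ with $L_\infty(0)=0$ and $|L_\infty|\le C(1+|k|)$.

We claim that $L_\infty$ is holomorphic. If not, then since $L_\infty$ is differentiable almost everywhere, there is a point $k_0$ at which
\[
L_\infty(k)=c+ikz+\beta\,\overline{(k-k_0)}+o(|k-k_0|)
\]
with $c,z,\beta\in\C$ and $\beta\ne0$. On a small circle about $k_0$, the function $L_\infty-c-ikz$ has winding number $-1$. Choose $c_m\in\R+2\pi i\Z$ with $c_m/R_m\to c$. By Theorem \ref{thm: AP}(iii),
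\[
R_m^{-1}\big(L(R_mk)-\delta(z,R_mk)-c_m\big)\longrightarrow L_\infty(k)-ikz-c
\]
uniformly on that circle. For large $m$, a difference of two solutions of \eqref{log eq} thus has winding number $-1$ on a circle, which is impossible. So $L_\infty$ is entire, and by Liouville's theorem $L_\infty(k)=ikw$ for some $w\in\C$.

\medskip\noindent{\bf Identifying the point}\medskip

\noindent We now argue as in \cite[\S8]{AP}. If $z\ne w$, then for large $m$ the function $L-\delta(z,\cdot)$ has winding number $1$ on $|k|=R_m$. It vanishes at $k=0$, so it has no other zero. On the other hand, fix $k\ne0$. The continuous map $z\mapsto\delta(z,k)$ differs from $ikz$ by a bounded function, so it is onto. Hence $L(k)=\delta(z,k)$ for some $z$, and necessarily $z=w$.

Restoring the signs, we have points $w^\pm$ with $U^\pm(k)=u^\pm(w^\pm,k)$ for all $k$. By \eqref{positive det}, the imaginary part of $\delta^+(w^+,k)-\delta^-(w^-,k)$ stays in $(-\pi/2,\pi/2)$. Theorem \ref{thm: AP}(iii) now forces $w^+=w^-=:w$.

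\medskip\noindent{\bf Passing to all solutions}\medskip

\noindent The real measure $\nu=\omega^+-\delta_w$ has mass zero and annihilates every $\Re\psi_{k,c}$. Choose $R>\max(1,|w|)$, and let $\nu'$ be the balayage of $\nu$ onto the circle $|z|=R$ for the conductivity $s$. Then $\nu'$ has a smooth density and annihilates the same functions. Let $V$ be a finite energy solution of $-\dv(s\nabla V)=\nu'$ in $\C$. For $|z|>R$ we have $\partial V=\sum_{m\ge1}a_mz^{-m-1}$, and Green's formula gives
\[
\Im\oint_{|z|=2R}\psi_{k,c}\,\partial V\,dz=0.
\]
Suppose that $a_m$ is the first nonzero coefficient. Outside $\Dc$ the function $e^{-ikz}\psi_{k,c}=c+O(1/z)$ is holomorphic, and it is bounded on $|z|=2R$ uniformly for $|k|\le1$. The integral is therefore $2\pi i\,c\,a_m(ik)^m/m!+O(|k|^{m+1})$ as $k\to0$. Since $c$ is arbitrary, this is a contradiction. So $V$ is constant outside the circle, hence also inside it, and $\nu'=0$.

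The Green potential of $\nu$ in the disc $|z|<R$ thus has zero Cauchy data on $|z|=R$. By unique continuation it vanishes off $K=\overline\Omega\cup\{w\}$, whose complement in that disc is connected. As in the Runge argument of \cite{Lax}, it follows that $\nu$ annihilates every $s$-harmonic function defined near $K$. If $w$ were outside $\overline\Omega$, the function equal to $0$ near $\overline\Omega$ and to $1$ near $w$ would contradict this. So $w\in\overline\Omega$.

Return to the original coordinates. We have shown that $\int u\,d\omega^+=u(w)$ for every $u$ that is $\gamma$-harmonic near $\Dc$. A $\gamma$-harmonic function $u$ on $\D$ that is H\"older continuous on $\Dc$ is a uniform limit of such functions. To see this, solve the Dirichlet problem on $|x|<1+\eps$ with data $u(x/|x|)$, and use the boundary H\"older estimate, which is uniform in $\eps$. Hence $\Re\chi(h)=\Re h(w)$ for all $h\in\cW$. The same argument for the conductivity $1/s$, which interchanges $u^+$ and $u^-$, gives $\Im\chi(h)=\Im h(w)$.
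\end{proof}

\subsection{Proof of Theorem \ref{thm B}}\label{subsec: proof B}

Choose smooth conductivities $\gamma_j$ that converge to $\gamma$ almost everywhere, with common ellipticity constants. Their harmonic maps converge to $X$ in $H^1$ and uniformly, so their stresses converge weakly to $\sigma_\gamma$. Their forms converge to $Q_\gamma$. Proposition \ref{prop: continuity} therefore gives $Q_{\sigma_\gamma}=Q_\gamma$.

Now let $\sigma=\cof D^2\vp$ be any generalized conductivity with $Q_\sigma=Q_\gamma$. We shall prove that, after adding an affine function to $\vp$,
\begin{equation}\label{gradient}
\nabla\vp=(-v^{x_2},v^{x_1})\circ X^{-1}\quad\text{almost everywhere in }\D,
\end{equation}
where $X$ and the $v^{x_l}$ are those of $\gamma$. The right-hand side does not depend on $\sigma$, so this will prove (1).

Put $\vp_j(x)=r_j^{-2}(\vp*\rho_{1/j})(r_jx)+|x|^2/j$ with $r_j=1-2/j$, and $\sigma_j=\cof D^2\vp_j$. Each $\sigma_j$ is a smooth elliptic conductivity on $\Dc$ whose harmonic map is the identity, so it is its own stress. Moreover $\sigma_j\to\sigma$ weakly on $\Dc$. By Proposition \ref{prop: continuity}, $Q_{\sigma_j}\to Q_\gamma$. Let $u_j^f+iv_j^f$ be the conjugate pairs of $\sigma_j$, with $v_j^f$ of mean zero on $S$. Lemma \ref{lemma: Lipschitz} gives
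\begin{equation}\label{gradient bounds}
|\nabla u_j^f|\le C\|f\|_{C^2},\qquad|\nabla v_j^f|\le C\|f\|_{C^2}\tr\sigma_j=C\|f\|_{C^2}\,\Delta\vp_j .
\end{equation}
Add a linear function to $\vp_j$ so that $\nabla\vp_j$ has mean zero on $S$. Then $\nabla\vp_j=(-v_j^{x_2},v_j^{x_1})$. By \eqref{gradient bounds}, each sequence $v_j^f$ is bounded in $W^{1,1}(\D)$. After passing to a subsequence and adding an affine function to $\vp$, we therefore still have $\vp_j\to\vp$ locally uniformly.

We need two properties of the conjugates. The first is that
\begin{equation}\label{trace convergence}
v_j^f|_S\longrightarrow\Theta_\gamma f\quad\text{in }L^1(S).
\end{equation}
To see this, note that $v_j^f$ is precompact in $L^1(\D)$. Since $\sigma(S)=0$, \eqref{gradient bounds} shows that $\limsup_j\|\nabla v_j^f\|_{L^1(r<|x|<1)}\to0$ as $r\to1$. The trace inequality
\[
\|v\|_{L^1(S)}\le C\|\nabla v\|_{L^1(r<|x|<1)}+C_r\|v\|_{L^1(\D)}
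\]
then shows that the traces are precompact in $L^1(S)$. By \eqref{Theta} and polarization, every limit point has derivative $\Lambda_\gamma f$. It also has mean zero, and \eqref{trace convergence} follows.

The second is that, if $\vp$ is differentiable at $p\in\D$ and $B_r$ is the disc of radius $r$ about $p$, then
\begin{equation}\label{oscillation}
\osc_{B_r}v_j^f\le C\|f\|_{C^2}\sup_{\partial B_{2r}}|\nabla\vp_j-\nabla\vp(p)|,\qquad\text{and hence}\qquad\lim_{r\to0}\limsup_{j\to\infty}\,\osc_{B_r}v_j^f=0.
\end{equation}
Indeed, by the maximum principle the oscillation is at most $\int_{\partial B_t}|\nabla v_j^f|$ for every $t\in(r,2r)$. Average over $t$, use \eqref{gradient bounds}, and apply the divergence theorem to $\nabla\vp_j-\nabla\vp(p)$ on $B_{2r}$. This gives the inequality. The limit follows because gradients of the convex functions $\vp_j$ accumulate only at subgradients of $\vp$, and these tend to $\nabla\vp(p)$ at $p$.

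Fix such a point $p$. By \eqref{gradient bounds}, \eqref{oscillation} and the bound in $L^1$, the values $u_j^f(p)$ and $v_j^f(p)$ are $O(\|f\|_{C^2})$. We can therefore pass to a subsequence along which, for every smooth $f$, the functions $u_j^f$ converge uniformly and the numbers $v_j^f(p)$ converge. For $h=u^f+iv^f+it\in\cW$, put
\[
h_j=u_j^f+iv_j^f+it,\qquad\chi(h)=\lim_{j\to\infty}h_j(p).
\]
The functional $\chi$ is real-linear. We claim that $\chi(h)\in h(\Dc)$.

Suppose not. The relation $\chi(h)\notin h(\Dc)$ persists if we replace $f$ by $f+\eps x_1$ with $\eps$ small, and this adds $\eps x_1$ to $u_\infty=\lim u_j^f$. We may thus assume that $u_\infty$ is not constant on any neighbourhood of $p$. Let $E$ be a closed disc about $\chi(h)$ that does not meet $h(\Dc)$. By \eqref{gradient bounds} and \eqref{oscillation} there is $r>0$ such that $h_j(B_r)\subset E$ for all large $j$. By \eqref{trace convergence} we may assume that $h_j\to h$ on $S$ outside a null set $Z$. The set $f(Z)$ is null, and so is the set of critical values of $f$. Choose $y$ in the interior of the interval $u_\infty(B_r)$ and outside both of these sets.

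For large $j$ there is $p_j\in B_r$ with $u_j^f(p_j)=y$. Put $\zeta_j=h_j(p_j)\in E$. The curves $h_j|_S$ and $h|_S$ have the same real part $f$. The linear homotopy between them can therefore meet $\zeta_j$ only over the finite set $f^{-1}(y)$. On that set $h_j\to h$, and $h$ takes its values outside $E$. So for large $j$ the homotopy avoids $\zeta_j$, and the two curves have the same winding number about it. For $h$ this number is zero, since $\zeta_j\notin h(\Dc)$. For $h_j$ it is positive, since $h_j$ is a nonconstant conjugate pair that takes the value $\zeta_j$ in $\D$. This contradiction proves the claim.

By Proposition \ref{prop: points}, $\chi$ is evaluation at some $w\in\Dc$. Taking $f=x_1$ and $f=x_2$, we find that $p=X(w)$ and $\nabla\vp(p)=(-v^{x_2}(w),v^{x_1}(w))$. A convex function is differentiable almost everywhere, so \eqref{gradient} holds and (1) is proved.

For (2), the stresses of the $\cM_j$ have bounded mass by \eqref{stress basic}. By Proposition \ref{prop: continuity}, every weak limit point is a divergence-free generalized conductivity with form $Q_\gamma$. By (1) it equals $\sigma_\gamma$. The statement about potentials follows from the last paragraph of Section \ref{subsec: networks}.\qed

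\subsection{Proof of Theorem \ref{thm C}}\label{subsec: proof C}

Suppose first that $Q=Q_\gamma$ with $\gamma$ elliptic. Condition (1) follows from Theorem \ref{thm A} and the trace theorem. If the forms of the networks $\cN_j$ converge to $Q$, then by Theorem \ref{thm B} we have $m_{\cN_j}\to\MA(\vp)$, where $\vp$ is the potential of $\sigma_\gamma$. To compute this measure, take smooth $\gamma_j\to\gamma$ as in Section \ref{subsec: proof B}. Their harmonic maps $X^j$ are diffeomorphisms of $\D$ \cite{AN}, and the density of the stress of $\gamma_j$ has determinant $(\det\gamma_j)\circ(X^j)^{-1}$. For $\eta\in C_c(\D)$ we get
\[
\int\eta\,d\MA(\vp)=\lim_{j\to\infty}\int\eta(X^j)\det\gamma_j\,\det DX^j\,dx=\int\eta(X)\det\gamma\,\det DX\,dx.
\]
The same limit without the factor $\det\gamma_j$ shows that $X$ pushes $\det DX\,dx$ forward to Lebesgue measure. Hence $\MA(\vp)$ has density $(\det\gamma)\circ X^{-1}$, and (2) holds for every sequence of networks.

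Conversely, assume (1), and assume (2) for one sequence. As in Section \ref{subsec: n=2}, a subsequence of the stresses converges to a generalized conductivity $\sigma=\cof D^2\vp$ with $Q_\sigma=Q$. By (2), $\MA(\vp)=\varrho\,dx$ with $a\le\varrho\le b$. The measure $\sigma$ need not be elliptic, and it remains to find coordinates in which the medium is.

\medskip\noindent{\bf Smooth approximation and isothermal coordinates}\medskip

\noindent Let $r<r'<1$. On the disc of radius $r'$, solve $\det D^2\phi=\varrho*\rho_\delta$ with boundary values $\vp*\rho_\delta$. The convex solution is smooth \cite{CNS}. As $\delta\to0$ it converges locally uniformly to $\vp$, by the stability of Alexandrov solutions \cite{Gutierrez}. Choose $r$ so that $\sigma$ does not charge the circle $|x|=r$, and consider $r^{-2}\phi(rx)$ on $\Dc$. Letting $\delta\to0$ and then $r\to1$, we obtain smooth divergence-free conductivities $\sigma_j$ on $\Dc$ such that
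\[
a\le\det\sigma_j\le b,\qquad\sigma_j\to\sigma\ \text{ weakly on }\Dc.
\]
By Proposition \ref{prop: continuity}, $Q_{\sigma_j}\to Q$.

Let $Z_j$ be an orientation-preserving diffeomorphism of $\Dc$, with $Z_j(0)=0$, that pulls $\sigma_j$ back to a scalar conductivity $s_j$. Then $\sqrt a\le s_j\le\sqrt b$. The maps $Z_j$ are bounded in $H^1$, because $\int s_j|DZ_j|^2dx=\tr\sigma_j(\Dc)$. By Spagnolo's compactness theorem \cite{Spagnolo}, a subsequence of the $s_j$ $G$-converges to a symmetric conductivity $\tilde\gamma$ with $\sqrt a\,I\le\tilde\gamma\le\sqrt b\,I$. This implies that if $s_j$-harmonic functions $U_j$ converge weakly in $H^1$ to $U$, then $s_j\nabla U_j\to\tilde\gamma\nabla U$ weakly in $L^2$. In particular $U$ is $\tilde\gamma$-harmonic, and an integration by parts gives
\begin{equation}\label{local energy}
\int\eta\,s_j|\nabla U_j|^2\,dx\longrightarrow\int\eta\,\tilde\gamma(\nabla U,\nabla U)\,dx,\qquad\eta\in C_c^\infty(\D).
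\end{equation}
By Helly's theorem we may also assume that $Z_j|_S$ converges pointwise to a map $g\in H^{1/2}(S,S)$, which has a nondecreasing lift that increases by $2\pi$ over a period.

Fix $f$, let $u_j^f$ be its $\sigma_j$-harmonic extension, and put $U_j=u_j^f\circ Z_j$. These functions converge weakly in $H^1$ to the $\tilde\gamma$-harmonic function $U$ with boundary value $f\circ g$. We check that no energy is lost at the boundary. Fix $r<1$. The continuum $K_j=Z_j^{-1}(\{|x|\le r\})$ contains $0$. Its capacity in $\D$ is bounded uniformly in $j$, as one sees by composing $Z_j$ with a fixed cutoff function. By Gr\"otzsch's theorem, the $K_j$ lie in one compact set $K\subset\D$. Lemma \ref{lemma: Lipschitz} gives
\[
\limsup_{j\to\infty}\int_{\D\setminus K}s_j|\nabla U_j|^2\,dx\le C\|f\|_{C^2}^2\,\tr\sigma(\{r\le|x|<1\}),
\]
and the right-hand side tends to $0$ as $r\to1$. Together with \eqref{local energy}, this proves that
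\begin{equation}\label{composition}
Q(f)=Q_{\tilde\gamma}(f\circ g),
\end{equation}
where $Q_{\tilde\gamma}$ is extended to $H^{1/2}(S)$ in the usual way.

\medskip\noindent{\bf The boundary correspondence}\medskip

\noindent The map $g$ is not almost everywhere constant, because $Q(x_1)+Q(x_2)=\lim\tr\sigma_j(\Dc)\ge2\pi\sqrt a$. Its lift therefore has no jump of size $2\pi$. It has no smaller jump either, since a function in $H^{1/2}$ cannot have two distinct one-sided limits at a point. So $g$ is continuous and monotone of degree one.

The form $Q_{\tilde\gamma}$ is comparable to the square of the $H^{1/2}$ seminorm. By \eqref{composition} and condition (1), composition with $g$ is thus bounded on $H^{1/2}(S)$ modulo constants. Suppose that $g$ were equal to a constant $p$ on an arc $I$. Choose a closed arc $I'$ with $p\notin g(I')$. There are smooth functions $f$ of arbitrarily small $H^{1/2}$ norm with $f(p)=1$ and $f=0$ on $g(I')$. But $f\circ g$ equals $1$ on $I$ and $0$ on $I'$, so its seminorm is bounded below. This is a contradiction, and so $g$ is a homeomorphism.

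An orientation-preserving homeomorphism of the circle that acts boundedly on $H^{1/2}$ is quasisymmetric, and it extends to a quasiconformal map $G$ of the disc \cite{BA,NS}. The push-forward $\gamma=G_*\tilde\gamma$ is elliptic, and $\det\gamma=(\det\tilde\gamma)\circ G^{-1}$ takes values in $[a,b]$. By \eqref{composition}, $Q_\gamma=Q$. This completes the proof of Theorem \ref{thm C}.\qed

\vspace{10pt}

We end with two examples and a remark on the scope of the results.

\begin{example}
Let $\lambda$ be a finite measure on the circle and $0<\beta\le2$. The measure $dJ=|x-y|^{-\beta}d\lambda(x)\,d\lambda(y)$ on $\{x\neq y\}$ defines a totally positive jump form. Indeed, a M\"obius transformation sends two complementary arcs to the two half-lines. Up to positive factors in each variable, it turns the kernel into $(s+t)^{-\beta}$ with $s,t>0$. This is a positive multiple of $\int_0^\infty e^{-rs}e^{-rt}r^{\beta-1}dr$, whose minors are nonnegative by the Cauchy--Binet formula. By Theorem \ref{thm A}, each such $J$ is the Dirichlet-to-Neumann kernel of a planar generalized conductivity, however singular $\lambda$ may be.
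\end{example}

\begin{example}
Take three equally spaced boundary vertices. The triangle with conductances $1$ and the star with conductances $3$ have the same response matrix. By Proposition \ref{prop: continuity}, applied to constant sequences, their stresses have the same form. One stress is carried by three chords and the other by three radii. So a totally positive jump form need not determine the potential in Theorem \ref{thm A}, and the ellipticity of $\gamma$ cannot simply be dropped from Theorem \ref{thm B}.
\end{example}

\begin{remark}
Theorem \ref{thm B} gives no rate of convergence, and condition (2) of Theorem \ref{thm C} is a condition on a limit. The conductivities constructed in Section \ref{subsec: n>2} are not elliptic in general, and we do not characterize the forms of elliptic conductivities for $n\ge3$. Our use of the argument principle is also specific to the real Dirac system of Section \ref{subsec: conjugation}. It does not apply to the twisted operators with a real spectral parameter studied in \cite{Valero1}.
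\end{remark}

\end{document}
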